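\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dL}{d_{\mathrm{Lip}}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Id}{Id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\begin{document}

\title[Removing small eigenvalues by bounded deformations]{Removing small eigenvalues of closed hyperbolic surfaces by bounded deformations}
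\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a sufficiently thick part of moduli space, any spectral gap can be turned into a nearly optimal one by a deformation of bounded size. Given $\lambda,\delta>0$, there are $K$ and $L$, independent of the genus and of $k$, such that every closed hyperbolic surface with systole at least $L$ and $\lambda_k\geq\lambda$ is $K$-bi-Lipschitz to a hyperbolic surface with $\lambda_k\geq\frac14-\delta$. This applies in particular to compact congruence surfaces of large level.

As consequences, every expander family is uniformly quasi-isometric to a family of hyperbolic surfaces with $\lambda_1\geq\frac14-\delta$, and every non-abelian finite simple group $G$ acts freely on such a surface of genus at most $|G|(\log|G|)^{C(\delta)}$. The proof combines an exact formula for the average second variation of a small eigenvalue with the theorem of Marcus, Spielman and Srivastava.
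\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Let $X$ be a closed Riemann surface of genus $g\geq2$ with its hyperbolic metric, and write the eigenvalues of its Laplacian, repeated according to multiplicity, as
\[0=\lambda_0(X)<\lambda_1(X)\leq\lambda_2(X)\leq\cdots.\]
The hyperbolic plane $\HH$ has no spectrum below $\frac14$, so the \emph{small} eigenvalues, those in $(0,\frac14)$, come from the global shape of $X$.

Buser observed that $\lambda_{2g-3}$ can be arbitrarily close to $0$ (see \cite{Bus92}), and Otal and Rosas \cite{OR09} proved that $\lambda_{2g-2}>\frac14$. Let $\M_g$ be the moduli space and let $\M_g^{\geq\eps}$ be its thick part, where the systole $\sys(X)$ is at least $\eps$. Wu and Xue \cite{WX22a} proved that for fixed $k$ and $\eps$, the minimum of $\lambda_k$ on $\M_g^{\geq\eps}$ has order $g^{-2}$. This holds however large $\eps$ is. Thus a long systole does not by itself prevent small eigenvalues.

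At the other extreme, Huber \cite{Hub74} showed that $\lambda_1\leq\frac14+o(1)$ as $g\to\infty$. Selberg's conjecture predicts $\lambda_1\geq\frac14$ for congruence surfaces, where the known bounds are $\frac3{16}$ \cite{Sel65} and $\frac{975}{4096}$ \cite{KS03}. The existence of closed surfaces with $g\to\infty$ and $\lambda_1\to\frac14$, a conjecture discussed in \cite{WX22a}, was established by Hide and Magee \cite{HM23}. This behavior is now known to be typical. For random covers it was proved by Magee, Puder and van Handel \cite{MPvH25}. For the Weil--Petersson measure it was proved by Anantharaman and Monk \cite{AM25}, after \cite{WX22b,LW24}, and with a polynomial rate by Hide, Macera and Thomas \cite{HMT25}. See \cite{Pet26} for a survey.

All of these theorems draw a new surface from a random model. Here we start from a \emph{given} surface and ask how far it must be moved in $\M_g$ to get rid of its small eigenvalues. We show that for long systole the only obstruction is the obvious one.\\

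\noindent\textbf{Notation.} For $X,Y\in\M_g$, let $\dL(X,Y)$ be the infimum of $\log K$ over all $K$-bi-Lipschitz orientation preserving homeomorphisms $X\to Y$. It bounds the Teichm\"uller distance from above. By the min-max principle,
\begin{equation}\label{obvious}
|\log\lambda_k(X)-\log\lambda_k(Y)|\leq4\,\dL(X,Y)\qquad(k\geq1).
\end{equation}

\begin{theorem}\label{mt-1}
For $\lambda,\delta\in(0,\frac14)$ there are constants $C(\delta)$ and $L=L(\lambda,\delta)$ with the following property. For every $g$ and every $X\in\M_g^{\geq L}$ there is $Y\in\M_g$ such that
\[\dL(X,Y)\leq C(\delta)\log\frac1{4\lambda}\]
and, for every $k$,
\[\lambda_k(X)\geq\lambda\quad\Longrightarrow\quad\lambda_k(Y)\geq\frac14-\delta.\]
\end{theorem}

\begin{rem*}
\begin{enumerate}
\item By \eqref{obvious}, the dependence of the distance on $\lambda$ has the right order as $\lambda\to0$. By Huber's bound, $\frac14$ cannot be replaced by a larger number.
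\item We do not reach $\frac14$ itself, and our $C(\delta)$ is not bounded as $\delta\to0$. We do not know whether the conclusion holds in large genus, with a larger distance, on every thick part $\M_g^{\geq\eps}$.
\end{enumerate}
\end{rem*}

Fix a maximal order in an indefinite quaternion division algebra over $\mathbb{Q}$. For $N\geq3$ let $\Gamma(N)$ be the group of its elements of norm one that are congruent to $1$ modulo $N$, and let $X(N)=\Gamma(N)\backslash\HH$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Suppose that $\sys(X_n)\to\infty$. Then $\liminf\lambda_1(X_n)>0$ if and only if for every $\delta>0$ there are surfaces $Y_n$ with
\[\sup_n\dL(X_n,Y_n)<\infty\quad\text{and}\quad\liminf_{n\to\infty}\lambda_1(Y_n)\geq\tfrac14-\delta.\]
\item For every $\delta>0$ there is $K(\delta)$ such that, for all large $N$, the congruence surface $X(N)$ is $K(\delta)$-bi-Lipschitz to a hyperbolic surface with $\lambda_1\geq\frac14-\delta$.
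\end{enumerate}
\end{corollary}

Part (2) is a version of Selberg's conjecture up to an error $\delta$ and a bounded distortion. It says nothing new about $\lambda_1(X(N))$ itself. It does contain the existence theorem of Hide and Magee, with a proof that uses neither strong convergence nor Weil--Petersson volumes.

The deformation can also be made to respect a covering.

\begin{theorem}\label{mt-2}
The constant $L$ in Theorem \ref{mt-1} can be chosen so that the following also holds. If $X\to Z$ is a finite covering of closed hyperbolic surfaces, $X$ has genus $g$, and $\sys(Z)\geq L\log\log(10g)$, then $Y$ can be obtained by lifting a hyperbolic metric from $Z$.
\end{theorem}

These theorems give nearly optimal surfaces with prescribed coarse geometry, or with an isometry group whose order is within a power of $\log g$ of the Hurwitz bound $84(g-1)$.

\begin{theorem}\label{mt-3}
Let $0<\delta<\frac14$.
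\begin{enumerate}
\item For every expander family $(\sG_n)$ of graphs of bounded degree there are closed hyperbolic surfaces $Y_n$ with $\lambda_1(Y_n)\geq\frac14-\delta$ such that $Y_n$ is quasi-isometric to $\sG_n$ with constants independent of $n$.
\item There is $C'(\delta)$ such that every non-abelian finite simple group $G$ acts freely by isometries on a closed hyperbolic surface with $\lambda_1\geq\frac14-\delta$ and genus at most $|G|(\log|G|)^{C'(\delta)}$.
\end{enumerate}
\end{theorem}

All of the above follows by iterating one small step.

\begin{proposition}\label{step}
There is a universal constant $C_1$, and for each $\delta\in(0,\frac14)$ a constant $a_0(\delta)>0$, such that for all $a\in(0,a_0]$ and $\lambda_*>0$ there is $L_0$ with the following property. Let $\pi:X\to Z$ be a finite covering of closed hyperbolic surfaces, with $X$ of genus $g$. Assume one of the following.

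$(a)$. $X=Z$ and $\sys(Z)\geq L_0$.

$(b)$. $\sys(Z)\geq L_0\log\log(10g)$.

\noindent Let $\lambda_*\leq\lambda\leq\frac14-\delta$ and $\lambda_k(X)\geq\lambda$. Then $Z$ has a hyperbolic metric, $e^{C_1a}$-bi-Lipschitz to the given one, whose lift $Y$ to $X$ satisfies
\[\lambda_k(Y)\geq(1+\sqrt\delta\,a^2)\lambda.\]
\end{proposition}

The idea is to move $X$ by an amount $a$ in the direction of a sum of independent, localized quadratic differentials. The first variation of the spectrum has mean zero. When the systole is long, the mean second variation of a small eigenvalue $\lambda$ can be computed in $\HH$, and it equals a positive constant times
\[\lambda\sqrt{1-4\lambda}.\]
So small eigenvalues drift upwards until they reach $\frac14$. There may be on the order of $g$ of them, and all must be moved at once, with constants independent of $g$. The Marcus--Spielman--Srivastava theorem \cite{MSS15} provides one outcome that behaves like the mean on the whole span of their eigenfunctions.

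\begin{rem*}
The closest earlier work that we know is the following. Magee \cite{Mag24} and Hide--Petri \cite{HP24} move $\lambda_1$ through $[0,\frac14]$ by a long sequence of small changes to a double cover, controlled by the delocalization estimates of \cite{GLST21}. They take a nearly optimal gap as an input. For graphs, Jeronimo, Mittal, Roy and Wigderson \cite{JMRW22} turn any expander into an almost Ramanujan one of larger degree, by a different method. The expansion of the hyperbolic metric in Section \ref{sec-var} is a form of the classical one \cite{Wol86,Wolf89}.
\end{rem*}

\subsection*{Plan of the paper.} Section \ref{sec-pre} collects facts about forms on $\HH$, small eigenfunctions and sums of matrices. Section \ref{sec-var} computes the average second variation. Proposition \ref{step} is proved in Section \ref{sec-step}, and the remaining statements in Section \ref{sec-end}.

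%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec-pre}

Surfaces are connected and oriented, and $\Delta=d^*d$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the real $L^2$ inner product and its norm.

\subsection{Forms} We identify the real $1$-form $\operatorname{Re}v$ with the $(1,0)$-form $v$. This makes the cotangent bundle a Hermitian line bundle $\Omega$, on which multiplication by $\ii=\sqrt{-1}$ is the Hodge star up to sign. The Hodge Laplacian $\Delta_1$ commutes with $\ii$.

Suppose that $xf(x)$ is bounded on $[0,\infty)$. The operator $df(\Delta)d^*$ equals $\Delta_1f(\Delta_1)$ on the closure of the exact forms and vanishes on their orthogonal complement. Since $\ii$ exchanges exact and coexact forms,
\begin{equation}\label{hodge}
df(\Delta)d^*+\ii^{-1}\,df(\Delta)d^*\,\ii=\Delta_1f(\Delta_1).
\end{equation}

A section $q$ of $\Omega^2$ defines an endomorphism $h_q$ of $\Omega$, given in a unitary frame by $h_qv=q\bar v$. It is symmetric and traceless, and $h_q^2=|q|^2\Id$. If $q$ is a holomorphic quadratic differential, then $h_q$ is a Codazzi tensor.

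\subsection{Radial kernels} For $x,y\in\HH$ put $t=\cosh\dist(x,y)$, so that the area element on radial functions is $2\pi\,dt$. Let $\tau_{xy}$ be parallel transport from $y$ to $x$ along the geodesic.

Write $\lambda=s(1-s)$ with $s\in[\frac12,1]$. The Legendre functions $P=P_{s-1}$ and $Q=Q_{s-1}$ solve $((t^2-1)F')'+\lambda F=0$ on $(1,\infty)$. We use the standard facts
\[e^{(s-1)r}\leq P(\cosh r)\leq1,\qquad0<Q\leq Q_{-1/2},\qquad(t^2-1)(P'Q-PQ')=1.\]
As $t\to1$ we have $Q=-\frac12\log(t-1)+O(1)$ and $(t^2-1)Q'\to-1$. Also $Q_{-1/2}=O(t^{-1/2})$ at infinity. Define
\[\varphi_\lambda=P-\frac1{t+1}\int_1^tP,\qquad\psi_\lambda=\lambda Q-\frac1{t+1}\Big(1+\lambda\int_1^tQ\Big).\]
Both functions are continuous in $\lambda\in[0,\frac14]$, and
\begin{equation}\label{dom}
|\varphi_\lambda|\leq1,\qquad|\psi_\lambda|\leq Q_{-1/2}+C
\end{equation}
with a universal constant $C$. Put $U_1=(t-1)P'$ and $U_2=(t-1)Q'$. Legendre's equation gives
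\begin{equation}\label{U}
\lambda\varphi_\lambda=-(t+1)U_1',\qquad\psi_\lambda=-(t+1)U_2',
\end{equation}
and both $U_1$ and $U_2$ solve
\begin{equation}\label{ode}
U''+\frac2{t+1}U'+\frac\lambda{t^2-1}U=0.
\end{equation}
The spectrum of $\Delta_1$ on $\HH$ is $\{0\}\cup[\frac14,\infty)$, see \cite{Don81}.

\begin{lemma}\label{radial}
Let $0<\lambda<\frac14$.
\begin{enumerate}
\item If $\Delta_1v=\lambda v$ on $\HH$, then the average of $\tau_{xy}v(y)$ over a circle centered at $x$ is $\varphi_\lambda(t)v(x)$.
\item The operator $\lambda(\Delta_1-\lambda)^{-1}$ on $\HH$ has kernel $\frac1{2\pi}\psi_\lambda(t)\tau_{xy}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$ and $e\in\Omega_x$. We have $\Delta_1=\nabla^*\nabla-1$, and in the frame $\tau_{yx}e$ the connection form is tangent to the circles about $x$, with norm $\sqrt{(t-1)/(t+1)}$. Hence $\Delta_1$ acts on forms $y\mapsto k(t)\tau_{yx}e$ by
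\[k\longmapsto-((t^2-1)k')'-\frac2{t+1}k.\]
By \eqref{U} and \eqref{ode}, $\varphi_\lambda$ and $\psi_\lambda$ are eigenfunctions of this operator with eigenvalue $\lambda$. The first is the regular solution with value $1$ at $t=1$, which gives (1) after averaging $v$ over the rotations about $x$. The function $\psi_\lambda/(2\pi\lambda)$ has the singularity $-\frac1{2\pi}\log\dist(x,y)$ of a fundamental solution. It is $O(t^{-s})$ at infinity, hence square integrable. This gives (2).
\end{proof}

On $\Omega^2$ we use the kernel
\[b(x,y)=\frac4{(t+1)^2}\,\tau_{xy}.\]
For a unit vector $e\in\Omega^2_z$, the section $q_{z,e}(x)=b(x,z)e$ is holomorphic: in the disk model centered at $z$ it is a constant multiple of $dw^2$. The kernel $\frac3{4\pi}b$ is the Bergman kernel for quadratic differentials, so
\begin{equation}\label{bergman}
\int_\HH b(x,z)b(z,y)\,dz=\frac{4\pi}3\,b(x,y).
\end{equation}

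\subsection{Small eigenfunctions} The next estimate is of a standard type, compare \cite{GLST21}.

\begin{lemma}\label{deloc}
Let $\pi:X\to Z$ be a finite covering of closed hyperbolic surfaces with $\ell=\sys(Z)\geq2$. Let $u$ be a linear combination of eigenfunctions on $X$ with eigenvalues at most $\frac14-\theta^2$, where $\theta>0$. Then for every $z\in Z$,
\[\sum_{x\in\pi^{-1}(z)}u(x)^2\leq Ce^{-\theta\ell}\|u\|^2,\]
where $C$ is universal.
\end{lemma}

\begin{proof}
Put $T=\ell/2$. Integration over balls of radius $T$ multiplies an eigenfunction with parameter $s\geq\frac12+\theta$ by
\[2\pi\int_0^TP_{s-1}(\cosh r)\sinh r\,dr\geq ce^{(\frac12+\theta)T},\]
with $c>0$ universal. Thus $u(x)=\int_{B(x,T)}w$ for a function $w$ with $\|w\|\leq c^{-1}e^{-(\frac12+\theta)T}\|u\|$. The balls $B(x,T)$ with $x\in\pi^{-1}(z)$ are embedded and disjoint, and each has area at most $\pi e^T$. The Cauchy--Schwarz inequality gives the claim.
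\end{proof}

\subsection{Sums of matrices} We quote two results. The first is due to Marcus, Spielman and Srivastava \cite{MSS15} for matrices of rank one, and to Cohen \cite{Coh16} and Br\"and\'en \cite{Bra18} in general. See also \cite{Bow24}.

\begin{theorem}\label{mss}
Let $M_j$ be finitely many independent random positive semidefinite matrices, each taking finitely many values. Suppose that $\sum_j\EE M_j=\Id$ and $\tr\EE M_j\leq\beta$ for all $j$. Then $\|\sum_jM_j\|\leq(1+\sqrt\beta)^2$ with positive probability.
\end{theorem}

The second is the matrix Hoeffding inequality \cite[Theorem 1.3]{Tro12}. If $\Xi_j$ are independent symmetric $n\times n$ matrices of mean zero, and $\Xi_j^2\leq B_j$ with $B_j$ deterministic, then
\begin{equation}\label{hoeff}
\mathbb{P}\Big(\lambda_{\max}\Big(\sum_j\Xi_j\Big)\geq y\Big)\leq n\exp\Big(-\frac{y^2}{8\|\sum_jB_j\|}\Big).
\end{equation}

We need a version of these for sums whose terms depend on pairs of variables. We identify quadratic forms on a Euclidean space with symmetric operators.

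\begin{lemma}\label{select}
Let $I$ be a finite set with a symmetric and reflexive relation $\sim$, in which each element is related to at most $\nu$ elements. Let $T_j\geq0$, $j\in I$, be quadratic forms on a Euclidean space of dimension $n\geq1$, with $\sum_jT_j\leq\Id$. Let $\omega_j$, $j\in I$, be independent random variables, and let
\[F=\sum_{j\sim l}F_{jl}(\omega_j,\omega_l),\]
where the quadratic forms $F_{jl}$ always satisfy $\pm F_{jl}\leq T_j$ and $\pm F_{jl}\leq T_l$. Let $0<\beta\leq1$ and assume one of the following.

$(a)$. $\tr T_j\leq\beta$ for all $j$.

$(b)$. $\|T_j\|\log(2n)\leq\beta$ for all $j$.

\noindent Then some value of $(\omega_j)$ satisfies $F\geq\EE F-12\nu^2\sqrt\beta\,\Id$.
\end{lemma}

\begin{proof}
Color $I$ with $\nu$ colors so that distinct related elements have different colors. Let $F^{(c)}$ be the expectation of $F$ over the variables with color larger than $c$. Then $F^{(0)}=\EE F$ and $F^{(\nu)}=F$. We fix the variables one color at a time.

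Suppose that the colors below $c$ have been fixed. No term $F_{jl}$ involves two different variables of color $c$, and each variable occurs in at most $2\nu$ terms. Hence
\[F^{(c)}-F^{(c-1)}=-4\nu\sum_{j\text{ of color }c}\Xi_j(\omega_j),\qquad\EE\,\Xi_j=0,\qquad\pm\Xi_j\leq T_j.\]
It is enough to find values of these variables with $\sum\Xi_j\leq3\sqrt\beta\,\Id$.

Assume (a). The mean of a bounded random vector in a finite dimensional space is a convex combination of finitely many of its values. So we may replace the law of $\omega_j$ by a finitely supported law for which $\Xi_j$ still has mean zero. The matrices $M_j=T_j+\Xi_j$ are positive semidefinite with mean $T_j$. Add to this family deterministic positive semidefinite matrices of trace at most $\beta$, so that all the means add up to $\Id$. Theorem \ref{mss} gives values with $\Id+\sum\Xi_j\leq(1+\sqrt\beta)^2\Id\leq(1+3\sqrt\beta)\Id$.

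Assume (b). We can write $\Xi_j=T_j^{1/2}W_jT_j^{1/2}$ with $W_j$ symmetric and $\|W_j\|\leq1$, so $\Xi_j^2\leq\|T_j\|T_j$. By \eqref{hoeff}, the required bound fails with probability at most $n(2n)^{-9/8}<1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Second Variation}\label{sec-var}

We first expand the hyperbolic metric in the direction of a quadratic differential. The errors are pointwise and do not depend on the surface.

\begin{lemma}\label{deform}
For every $C_0>0$ there are $a_1,C_1>0$ with the following property. Let $q$ be a holomorphic quadratic differential on a closed hyperbolic surface $(Z,m)$ with $\|q\|_\infty\leq C_0$, and let $0<a\leq a_1$. Then $Z$ has a hyperbolic metric $m'$, $e^{C_1a}$-bi-Lipschitz to $m$, whose Dirichlet integral is $\langle A\,du,du\rangle$ and whose area is $\rho$ times that of $m$, where
\begin{align*}
A&=\Id-2ah_q+2a^2h_q^2+O(a^3),\\
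\rho&=1+a^2\big(2(\Delta+2)^{-1}|q|^2-|q|^2\big)+O(a^3).
\end{align*}
The implied constants depend only on $C_0$.
\end{lemma}

\begin{proof}
Put $h=ah_q$ and $|h|=a|q|$, and let $h$ act on tangent vectors through $m$. Let $m_h=m((\Id+h)\,\cdot\,,(\Id+h)\,\cdot\,)$. Its area density is $1-|h|^2$, and its Dirichlet integral is given by $A=(\Id-h)(\Id+h)^{-1}$. This $A$ has the stated expansion.

Since $\Id+h$ is a Codazzi tensor, $(\Id+h)^{-1}\nabla(\Id+h)$ is the Levi-Civita connection of $m_h$. So $m_h$ has curvature $-(1-|h|^2)^{-1}$. Let $m'=e^{2\sigma}m_h$ be the hyperbolic metric in its conformal class. It has the same Dirichlet integral, and the curvature equation reads
\[d^*(A\,d\sigma)=1-\rho,\qquad\rho=e^{2\sigma}(1-|h|^2).\]
The maximum principle gives $1\leq e^{2\sigma}\leq(1-\|h\|_\infty^2)^{-1}$. This proves the bi-Lipschitz bound, and shows that
\[d^*(A\,d\sigma)+2\sigma=|h|^2+O(a^4).\]

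Let $\sigma_2=(\Delta+2)^{-1}|h|^2$, so that $\sigma_2=O(a^2)$. Work on unit balls in the universal cover. The Cauchy estimates give $\|h\|_{C^1}=O(a)$, and the Schauder estimates then give $\|\sigma_2\|_{C^2}=O(a^2)$. Hence
\[d^*(A\,d\sigma_2)+2\sigma_2=|h|^2+O(a^3).\]
Subtracting and applying the maximum principle again, we get $\sigma=\sigma_2+O(a^3)$. The expansion of $\rho$ follows.
\end{proof}

Let $X=\Gamma\backslash\HH$ be closed and $0<\lambda<\frac14$. For a smooth function $u$ on $X$, let $v$ be the lift of $du$ to $\HH$. It is bounded, so $q_{z,e}\bar v\in L^2(\HH)$. Define
\begin{equation}\label{J}
J_\lambda(u)=-2\lambda\int_X\big\langle(\Delta_1-\lambda)^{-1}(q_{z,e}\bar v),\,q_{z,e}\bar v\big\rangle_{L^2(\HH)}\,dz.
\end{equation}
The integrand does not depend on the unit vector $e$, and it is a $\Gamma$-invariant function of $z$. We will see in Section \ref{sec-step} that $J_\lambda$ is the average second variation. Harmonic forms contribute to \eqref{J} with a positive sign, and the continuous spectrum contributes with a negative sign. The next proposition shows that the harmonic forms win for every $\lambda<\frac14$.

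\begin{proposition}\label{drift}
There is a continuous function $D$ on $[0,\frac14]^2$, independent of $X$, with
\[D(\lambda,\lambda)=\frac{8\pi}9\sqrt{1-4\lambda}\]
and with the following property. If $u_n$ are pairwise orthogonal eigenfunctions with eigenvalues $\mu_n\in(0,\frac14)$, then
\[J_\lambda\Big(\sum_nu_n\Big)=\sum_nD(\lambda,\mu_n)\|du_n\|^2.\]
\end{proposition}

\begin{proof}
By Lemma \ref{radial}(2), $J_\lambda(u)$ is the integral of a $\Gamma$-invariant function of $(x,y,z)$ over $x,y\in\HH$ and $z\in X$. It converges absolutely, by \eqref{dom} and because $|b(x,\cdot)|$ is bounded and integrable. So we may integrate over $x\in X$ and $y,z\in\HH$ instead.

Integrate first in $z$, using \eqref{bergman}. In a frame that is parallel along the geodesic from $x$ to $y$, both $\psi_\lambda\tau_{xy}$ and $b(x,y)$ are real scalars. We obtain
\[J_\lambda(u)=-\frac{16}3\int_X\int_\HH\frac{\psi_\lambda(t)}{(t+1)^2}\operatorname{Re}\big(\tau_{xy}v(y)\,\overline{v(x)}\big)\,dy\,dx.\]
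The forms $du_n$ are orthogonal and satisfy $\Delta_1du_n=\mu_ndu_n$. Hence Lemma \ref{radial}(1) gives the stated formula with
\[D(\lambda,\mu)=-\frac{32\pi}3\int_1^\infty\frac{\psi_\lambda(t)\varphi_\mu(t)}{(t+1)^2}\,dt.\]
By \eqref{dom} and dominated convergence, this is continuous on $[0,\frac14]^2$.

It remains to evaluate $D$ on the diagonal, and we may assume $0<\lambda<\frac14$. By \eqref{U},
\[D(\lambda,\lambda)=-\frac{32\pi}{3\lambda}\int_1^\infty U_1'U_2'\,dt.\]
Equation \eqref{ode} gives
\begin{align*}
(U_1'U_2')'&=-\frac4{t+1}U_1'U_2'-\frac\lambda{t^2-1}(U_1U_2)',\\
(U_1U_2)''&=2U_1'U_2'-\frac2{t+1}(U_1U_2)'-\frac{2\lambda}{t^2-1}U_1U_2.
\end{align*}
Using these, one checks that $U_1'U_2'$ is the derivative of
\[\Phi=\frac{(t^2-1)(t+2)}6\,U_1'U_2'+\frac{t^2-1}{12}\,(U_1U_2)'+\frac{\lambda(t+2)-1}6\,U_1U_2.\]

As $t\to1$, we have $U_1=O(t-1)$, the functions $U_1'$ and $U_2$ are bounded, and $U_2'$ grows logarithmically. So $\Phi\to0$. As $t\to\infty$, we have $P\sim c_1t^{s-1}$ and $Q\sim c_2t^{-s}$, and these asymptotics may be differentiated. The Wronskian gives $c_1c_2=(2s-1)^{-1}$. Therefore
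\[U_1U_2\sim\frac{\lambda\,t^{-1}}{2s-1},\qquad(U_1U_2)'\sim-\frac{\lambda\,t^{-2}}{2s-1},\qquad U_1'U_2'\sim\frac{\lambda^2t^{-3}}{2s-1}.\]
Since $1-4\lambda=(2s-1)^2$, it follows that
\[\int_1^\infty U_1'U_2'\,dt=\lim_{t\to\infty}\Phi=\frac{\lambda(4\lambda-1)}{12(2s-1)}=-\frac\lambda{12}\sqrt{1-4\lambda}.\]
This gives the stated value of $D(\lambda,\lambda)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition \ref{step}}\label{sec-step}

The parameters are chosen in the following order: first $\delta$, then a small $a$, then a large radius $R=R(\delta,a)$, and finally $L_0$. In this section $C$ and all implied constants depend only on $\delta$, while $C_R$ may also depend on $R$. We always assume that $R\geq3$ and $\sys(Z)\geq20R$. Objects defined on $Z$ are pulled back to $X$ without change of notation. Put $\Lambda=\frac14-\frac\delta2$.

\subsection{A random quadratic differential} Let $\{z_j\}_{j\in I}$ be a maximal $1$-separated subset of $Z$. Let $V_j$ be the Voronoi cell of $z_j$, and let $w_j$ be its area. Choose independently, for each $j$, a pair $\omega_j=(z,e)$, with $z$ uniform in $V_j$ and $e$ uniform in the unit circle of $\Omega_z^2$.

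Lift $(z,e)$ to $\HH$. Let $q_j$ be $\sqrt{w_j}$ times the sum of the translates of $q_{z,e}$ under $\pi_1(Z)$. Define $p_j$ in the same way, after setting $q_{z,e}$ equal to zero outside $B(z,R)$. Put
\[q=\sum_jq_j,\qquad p=\sum_jp_j.\]
Then $q$ is a holomorphic quadratic differential on $Z$. The $p_j$ are independent and have mean zero, and $p_j$ is supported in the closed ball of radius $R+1$ about $z_j$.

We have $|b(x,z)|\leq16e^{-2\dist(x,z)}$, and a $1$-separated subset of $\HH$ has $O(e^r)$ points in any ball of radius $r$. So there is a universal $C_0$ such that, for every outcome,
\[\sum_j|p_j|\leq C_0,\qquad|q|\leq C_0,\qquad|q-p|\leq C_0e^{-R}.\]
Let $Y$ be the lift to $X$ of the metric given by Lemma \ref{deform}. The bi-Lipschitz bound then holds for every outcome, with a universal $C_1$.

Fix a smooth function $\chi:\mathbb{R}\to[0,1]$ that vanishes below $\frac14-\frac{3\delta}4$ and equals $1$ above $\Lambda$. Put $f(x)=\chi(x)/(x-\lambda)$. We take $R$ so large that the following three conditions hold.

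\begin{enumerate}
\item[(R1)] $C_0e^{-R}\leq a^2$, and the integral of $|b(x,\cdot)|^2$ outside $B(x,R)$ is at most $a^2$.
\item[(R2)] There is a radial probability density on $\HH$, supported in radius $R$, within $L^1$ distance $a$ of the kernel of $2(\Delta+2)^{-1}$. We denote convolution with it by $\mathcal{A}$.
\item[(R3)] There is a real function $\tilde f$ with $\sup_{x\geq0}x|\tilde f(x)-f(x)|\leq a$, such that the Fourier transform of $r\mapsto\tilde f(r^2)$ is supported in $[-R,R]$.
\end{enumerate}

Condition (R2) can be met because the kernel of $2(\Delta+2)^{-1}$ is itself a radial probability density. For (R3), convolve $f(r^2)$ with $R\kappa(Rr)$, where $\kappa$ is a real even Schwartz function of integral $1$ whose Fourier transform is supported in $[-1,1]$. The derivative of $f(r^2)$ is $O((1+r^2)^{-1})$, so the error is $O(R^{-1}(1+r^2)^{-1})$, uniformly in $\lambda\leq\frac14-\delta$.

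By finite propagation speed for the wave equation, $\tilde f(\Delta)$ and $\tilde f(\Delta_1)$ enlarge supports by at most $R$. On sections supported in a ball of radius $R$, they may be computed in $\HH$.

Set
\[H=h_p,\qquad W=\mathcal{A}|p|^2-|p|^2,\qquad S=2-4\,d\tilde f(\Delta)d^*.\]
All three are bounded by $C$. By Lemma \ref{deform}, (R1) and (R2),
\begin{equation}\label{expand}
A=\Id-2aH+2a^2H^2+O(a^3),\qquad\rho=1+a^2W+O(a^3).
\end{equation}

\subsection{Reduction to small eigenfunctions} Let $\mathcal{V}\subset H^1(X)$ be the closed span of the eigenfunctions with eigenvalue at least $\lambda$. It has codimension at most $k$, and $\lambda\|u\|^2\leq\|du\|^2$ on $\mathcal{V}$. Put
\[\sQ(u)=\langle A\,du,du\rangle-\lambda\int_X\rho u^2,\qquad\sQ_0(u)=\|du\|^2-\lambda\|u\|^2.\]
We will find an outcome for which
\begin{equation}\label{goal}
\sQ(u)\geq3\sqrt\delta\,a^2\|du\|^2\qquad\text{for all }u\in\mathcal{V}.
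\end{equation}
For small $a$ we have $\rho\leq3$, so $3\|du\|^2\geq\lambda\int\rho u^2$ on $\mathcal{V}$. Thus \eqref{goal} says that the Rayleigh quotient of $Y$ is at least $(1+\sqrt\delta\,a^2)\lambda$ on $\mathcal{V}$, and the proposition follows from the min-max principle.

Let $\sE$ be the span of the eigenfunctions with eigenvalue in $[\lambda,\Lambda]$. We give it the Euclidean norm $\|du\|$. On $\sE$ define the random quadratic form
\[F(u)=-2a\langle H\,du,du\rangle+a^2\langle SH\,du,H\,du\rangle-a^2\lambda\int_XWu^2.\]

\begin{lemma}\label{reduce}
Write $u\in\mathcal{V}$ as $u_0+u_1$, with $u_0\in\sE$ and $u_1$ orthogonal to $\sE$. If $a$ is small in terms of $\delta$, then for every outcome
\[\sQ(u)\geq\sQ_0(u_0)+F(u_0)-Ca^3\|du_0\|^2+a\|du_1\|^2.\]
\end{lemma}

\begin{proof}
Put $\eta=H\,du_0$. Insert \eqref{expand} into $\sQ(u_0+u_1)$. The terms of order $a^2$ that involve both $u_0$ and $u_1$ are bounded by
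\[Ca^2\|du_0\|\|du_1\|\leq Ca^3\|du_0\|^2+Ca\|du_1\|^2.\]
The terms that involve only $u_1$ add up to $\sQ_0(u_1)+O(a)\|du_1\|^2$. Moreover,
\[\sQ_0(u_1)\geq(1-\lambda/\Lambda)\|du_1\|^2\geq2\delta\|du_1\|^2.\]
It follows that
\begin{align*}
\sQ(u)\geq{}&\sQ_0(u_0)-2a\langle H\,du_0,du_0\rangle+2a^2\|\eta\|^2-a^2\lambda\int_XWu_0^2\\
&+\big[(1-Ca)\sQ_0(u_1)-4a\langle\eta,du_1\rangle\big]-Ca^3\|du_0\|^2+a\|du_1\|^2.
\end{align*}
Let $f_0(x)=(x-\lambda)^{-1}$ for $x>\Lambda$, and $f_0(x)=0$ otherwise. Completing the square in each eigenspace shows that the bracket is at least
\[-\frac{4a^2}{1-Ca}\langle df_0(\Delta)d^*\eta,\eta\rangle.\]
We have $0\leq xf_0(x)\leq C$ and $xf_0(x)\leq x\tilde f(x)+a$. Since $\|\eta\|\leq C_0\|du_0\|$, the bracket is at least $-4a^2\langle d\tilde f(\Delta)d^*\eta,\eta\rangle-Ca^3\|du_0\|^2$. This proves the lemma.
\end{proof}

\subsection{The mean of $F$}

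\begin{lemma}\label{mean}
For $u\in\sE$ we have $\EE F(u)=a^2J_\lambda(u)+O(a^3)\|du\|^2$.
\end{lemma}

\begin{proof}
The first term of $F$ has mean zero. Since the $p_j$ are independent and centered, $\EE|p(x)|^2$ is the integral of $|b(x,\cdot)|^2$ over a ball of radius $R$. This does not depend on $x$. Hence $\EE W=0$, and the third term of $F$ has mean zero as well.

In the second term, the contributions of pairs $p_j,p_l$ with $j\neq l$ have mean zero. The pull-back of $p_j$ is a sum of pieces, supported on the balls of radius $R$ about the points of one fibre of $\pi$. These balls are more than $R$ apart, so $S$ does not couple different pieces. The factor $w_j$ cancels the normalization of the uniform measure on $V_j$. Therefore
\[\EE\langle SH\,du,H\,du\rangle=\int_X\EE_e\langle S\eta'_{z,e},\eta'_{z,e}\rangle\,dz.\]
Here $v=du$, the form $\eta'_{z,e}$ is the restriction of $\eta_{z,e}=q_{z,e}\bar v$ to $B(z,R)$, and the inner product may be computed in $\HH$.

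The law of $e$ is invariant under multiplication by $\ii$. So by \eqref{hodge} we may replace $S$ by
\[\tfrac12(S+\ii^{-1}S\,\ii)=2-2\Delta_1\tilde f(\Delta_1).\]
On the spectrum $\{0\}\cup[\frac14,\infty)$ of $\Delta_1$ on $\HH$ we have $xf(x)=x/(x-\lambda)$. By (R3), the last operator is thus within $2a$ of $-2\lambda(\Delta_1-\lambda)^{-1}$ in norm. Finally, unfolding and (R1) give
\[\int_X\|\eta_{z,e}\|^2_{L^2(\HH)}\,dz=\frac{4\pi}3\|du\|^2,\qquad\int_X\|\eta_{z,e}-\eta'_{z,e}\|^2_{L^2(\HH)}\,dz\leq a^2\|du\|^2.\]
The lemma follows by comparison with \eqref{J}.
\end{proof}

\subsection{Choice of the outcome}

\begin{lemma}\label{choice}
If $L_0$ is large in terms of $\delta$, $a$ and $\lambda_*$, then there is an outcome such that $F(u)\geq\EE F(u)-a^3\|du\|^2$ for all $u\in\sE$.
\end{lemma}

\begin{proof}
We may assume $\sE\neq0$. Write $j\sim l$ if $\dist(z_j,z_l)\leq3R+2$. Each index is related to at most $C_R$ indices. Expanding $p=\sum p_j$ in the definition of $F$, and putting the linear terms on the diagonal, gives
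\[F=\sum_{j\sim l}F_{jl}(\omega_j,\omega_l).\]
Indeed, the other terms vanish because $S$ and $\mathcal{A}$ enlarge supports by at most $R$. Put
\[T_j(u)=\int_{\pi^{-1}B(z_j,5R)}\big(|du|^2+\lambda u^2\big).\]
Then $|F_{jl}(u)|\leq C\min\{T_j(u),T_l(u)\}$, and $\sum_jT_j(u)\leq C_R\|du\|^2$ on $\sE$.

Let $\ell=\sys(Z)$ and $\theta=\sqrt{\delta/2}$. Integration by parts against a cut-off function gives
\begin{equation}\label{cacc}
T_j(u)\leq C\int_{\pi^{-1}B(z_j,5R+1)}\big(u^2+(\Delta u)^2\big).
\end{equation}
Lemma \ref{deloc} applies to both $u$ and $\Delta u$, and $\|\Delta u\|^2\leq\|u\|^2\leq\lambda_*^{-1}\|du\|^2$ on $\sE$. Hence
\[\|T_j\|\leq C_R\lambda_*^{-1}e^{-\theta\ell}.\]
Also $\dim\sE\leq2g$ by \cite{OR09}. In case (b) of Proposition \ref{step} we conclude that
\[\|T_j\|\log(2\dim\sE)\leq C_R\lambda_*^{-1}(\log(10g))^{1-\theta L_0}.\]

In case (a), let $(\phi_n)$ be an $L^2$-orthonormal eigenbasis of $\sE$, with eigenvalues $\mu_n$. Applying Lemma \ref{deloc} to $u=\sum_n\phi_n(z)\phi_n$ gives $\sum_n\phi_n(z)^2\leq Ce^{-\theta\ell}$ for every $z$. Then \eqref{cacc} yields
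\[\tr T_j=\sum_n\mu_n^{-1}T_j(\phi_n)\leq C_R\lambda_*^{-1}e^{-\theta L_0}.\]

In both cases the bound tends to $0$ as $L_0\to\infty$, uniformly in $g$. After dividing the $T_j$ and $F$ by constants that depend only on $\delta$ and $R$, we may apply Lemma \ref{select} with $\beta$ as small as we wish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Take the outcome given by Lemma \ref{choice}. Let $u=u_0+u_1\in\mathcal{V}$, and write $u_0=\sum_nv_n$ as a sum of orthogonal eigenfunctions with eigenvalues $\mu_n\in[\lambda,\Lambda]$. Lemmas \ref{reduce}, \ref{mean} and \ref{choice}, together with Proposition \ref{drift}, give
\[\sQ(u)\geq\sum_n\Big(1-\frac\lambda{\mu_n}+a^2D(\lambda,\mu_n)-Ca^3\Big)\|dv_n\|^2+a\|du_1\|^2.\]
Since $\lambda\leq\frac14-\delta$, we have $D(\lambda,\lambda)\geq\frac{16\pi}9\sqrt\delta>5\sqrt\delta$. By uniform continuity there is $\eps_0=\eps_0(\delta)>0$ such that $D(\lambda,\mu)\geq4\sqrt\delta$ whenever $0\leq\mu-\lambda\leq\eps_0$. If instead $\mu_n-\lambda>\eps_0$, then $1-\lambda/\mu_n\geq4\eps_0$, while $D$ is bounded.

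So for $a\leq a_0(\delta)$, every coefficient in the sum is at least $3\sqrt\delta\,a^2$. Decreasing $a_0$ if necessary, we also have $a\geq3\sqrt\delta\,a^2$. This proves \eqref{goal}, and with it the proposition.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the Main Theorems}\label{sec-end}

\begin{proof}[Proof of Theorems \ref{mt-1} and \ref{mt-2}]
For Theorem \ref{mt-1} put $Z=X$. If $\lambda\geq\frac14-\delta$, take $Y=X$. Otherwise let $k$ be the least index with $\lambda_k(X)\geq\lambda$. It suffices to treat this $k$. Put $a=a_0(\delta)$ and
\[n=\left\lceil\frac{\log(1/(4\lambda))}{\log(1+\sqrt\delta\,a^2)}\right\rceil.\]
Since $4\lambda<1-4\delta$, the number $C_1an$ is at most $C(\delta)\log(1/(4\lambda))$ for a suitable $C(\delta)$. Let $L_0$ be given by Proposition \ref{step} with $\lambda_*=\lambda$, and put $L=e^{C_1an}L_0$.

Apply Proposition \ref{step} repeatedly. After $j$ steps the $k$-th eigenvalue is at least $(1+\sqrt\delta\,a^2)^j\lambda$, the metric on $Z$ is $e^{C_1aj}$-bi-Lipschitz to the original one, and its systole has been divided by at most $e^{C_1aj}$. So the systole hypothesis remains valid for $j\leq n$. We stop as soon as $(1+\sqrt\delta\,a^2)^j\lambda\geq\frac14-\delta$, which takes at most $n$ steps.
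\end{proof}

If $\gamma=1+Nx$ has reduced norm one, then its trace is $2-N^2\operatorname{nrd}(x)$. So for $N\geq3$ every nontrivial element of $\Gamma(N)$ has trace at least $N^2-2$ in absolute value, and
\begin{equation}\label{syscong}
\sys(X(N))\geq\log N.
\end{equation}
This is the argument of Buser and Sarnak \cite{BS94}.

\begin{proof}[Proof of Corollary \ref{cor}]
In (1), one direction is Theorem \ref{mt-1} and the other is \eqref{obvious}. For (2), Selberg's theorem and the Jacquet--Langlands correspondence give $\lambda_1(X(N))\geq\frac3{16}$, see \cite{Vig83}. Now use \eqref{syscong} and Theorem \ref{mt-1} with $\lambda=\frac3{16}$.
\end{proof}

For Theorem \ref{mt-3} we need surfaces of long systole whose spectral gap does not deteriorate as the systole grows. Say that an action of a group on a finite set has \emph{gap $\kappa$}, with respect to a finite subset $\Sigma$ of the group, if
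\[\sum_{\gamma\in\Sigma}\|\gamma\phi-\phi\|^2\geq\kappa\|\phi\|^2\]
for all functions $\phi$ of mean zero. Let $\mathbf{F}_n$ be the free group of rank $n$, with its standard generators.

\begin{lemma}\label{input}
Given $n\geq2$ and $\kappa>0$, there are $\lambda,C>0$ and, for every large prime $p$, a closed hyperbolic surface $Z_p$ with systole at least $\log p$ and genus at most $Cp^3$, with the following property. Let $\sG$ be the Schreier graph of an action of $\mathbf{F}_n$ with gap $\kappa$ on a finite set $V$. Then there is a covering $X\to Z_p$ of degree $|V|$ such that

$(a)$. $\lambda_1(X)\geq\lambda$.

$(b)$. $X$ is quasi-isometric to $\sG$, with constants depending only on $n$ and $p$.

$(c)$. If $\sG$ is a Cayley graph of a group $G$, the covering is regular with group $G$.
\end{lemma}

\begin{proof}
Fix $N$ such that $X(N)$ has genus at least $n$, and put $\Gamma=\Gamma(N)$. There is a surjection $\Gamma\to\mathbf{F}_n$. Its kernel is a nontrivial normal subgroup, so it contains a free subgroup $\Gamma_0$ of rank two. For large $p$, reduction modulo $p$ gives a homomorphism $\Gamma\to\SL_2(\FF_p)$ with kernel $\Gamma(Np)$. Put $Z_p=X(Np)$. The bounds on its systole and genus follow from \eqref{syscong} and $|\SL_2(\FF_p)|<p^3$.

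By \eqref{syscong}, every nontrivial element of $\Gamma_0\cap\Gamma(Np)$ has word length at least $c\log p$ in $\Gamma_0$, with $c>0$ fixed. By Dickson's list of subgroups, $\Gamma_0$ therefore maps onto $\SL_2(\FF_p)$ for large $p$. Bourgain and Gamburd \cite[Theorem 3]{BG08} proved that Cayley graphs of $\SL_2(\FF_p)$ of fixed degree and girth at least $c\log p$ form an expander family. So $\Gamma_0$ acts on $\SL_2(\FF_p)$ with a gap independent of $p$.

Let $\Gamma$ act diagonally on $\SL_2(\FF_p)\times V$. Fix a finite generating set $\Sigma$ of $\Gamma$ that contains the two generators of $\Gamma_0$ and lifts of the generators of $\mathbf{F}_n$. The functions of mean zero split into two orthogonal invariant subspaces: those that depend only on $V$, and those with mean zero on each set $\SL_2(\FF_p)\times\{y\}$. On the first we use the gap of $\mathbf{F}_n$. On the second we use the gap of $\Gamma_0$, which acts trivially on $V$. Thus the diagonal action has a gap with respect to $\Sigma$ that is independent of $p$ and $V$. In particular it is transitive.

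Let $X$ be the associated covering of $X(N)$. By Brooks \cite{Bro86}, a uniform gap for the Schreier graphs of finite covers of a fixed closed manifold gives a uniform lower bound for their first eigenvalues. This proves (a).

Since $\Gamma=\Gamma_0\Gamma(Np)$, the group $\Gamma(Np)$ maps onto $\mathbf{F}_n$, and $X$ is the covering of $Z_p$ associated with its action on $V$. This gives (c). It also gives (b): the surface $X$ is uniformly quasi-isometric to the Schreier graph of $V$ for a fixed generating set of $\Gamma(Np)$, and the image of that set is a fixed generating set of $\mathbf{F}_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-3}]
(1) After doubling the edges and adding loops, we may assume that all the graphs are regular of the same even degree. By Petersen's theorem they are then Schreier graphs of a fixed free group, with a uniform gap. Let $\lambda<\frac14$ be given by Lemma \ref{input}, and fix a large prime $p$ with $\log p\geq L(\lambda,\delta)$. The coverings of $Z_p$ given by the lemma have systole at least $\log p$, so Theorem \ref{mt-1} applies to them.

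(2) By \cite{KLN06,BGT11} there are $n$ and $\kappa>0$ such that every non-abelian finite simple group $G$ has $n$ generators for which its action on itself has gap $\kappa$. Let $\lambda<\frac14$ be given by Lemma \ref{input}. For a large constant $B$, choose a prime $p$ between $(\log|G|)^B$ and $2(\log|G|)^B$. The regular covering $X\to Z_p$ has genus
\[g\leq8C|G|(\log|G|)^{3B}.\]
Since $|G|\geq60$, we have $\log\log(10g)\leq\log\log|G|+\log B+O(1)$, while $\sys(Z_p)\geq B\log\log|G|$. So if $B$ is large in terms of $\delta$, Theorem \ref{mt-2} applies for every $G$. The resulting metric is lifted from $Z_p$, and therefore $G$ acts freely by isometries on $Y$.
\end{proof}

\end{document}
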